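\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\bn}{\bar n}
\newcommand{\fw}{\mathfrak{w}}

\begin{document}
\title[Control on hyperbolic surfaces with cusps]{Control for Schr\"odinger equation on hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the open sets from which the Schr\"odinger equation on a noncompact hyperbolic surface of finite area can be observed and controlled: they are the sets which are thick in every cusp, and any positive time suffices. For data in the discrete spectrum, every nonempty open set works. The proof extends the estimate of Dyatlov and Jin to surfaces with cusps and then follows Jin's argument for compact surfaces.
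\end{abstract}

\maketitle

\section{Introduction}
Let $M=\Gamma\backslash\mathbb H^2$, $\Gamma\subset\mathrm{PSL}_2(\R)$, be a noncompact hyperbolic surface of finite area, possibly with cone points, and let $\Delta$ be its Laplacian. The cusps have disjoint neighborhoods isometric to $\{x+iy: x\in\R/\mathbb Z,\ y>1\}$. We define the \emph{depth} $H$ to be $\log y$ on these neighborhoods and $0$ elsewhere.

On compact hyperbolic surfaces, Jin \cite{jin} obtained observability from any open set in any time. His starting point was a stationary estimate from \cite{dj}, in which the coefficient of the equation tends to zero at high energy. Our first result is an estimate of this kind on $M$.

\begin{thm}\label{t:semi}
Let $\Omega\subset M$ be a nonempty open set and $A>0$. There exist $C,\lambda_0>0$ such that for all $\lambda\geq\lambda_0$ and all $u$ in the domain of $\Delta$,
\begin{equation}\label{e:semi}
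\|u\|_{L^2(M)}\leq C\|u\|_{L^2(\Omega)}+C\|u\|_{L^2(H>A\log\lambda)}
+C\frac{\log\lambda}{\lambda}\|(\Delta+\tfrac14+\lambda^2)u\|_{L^2(M)}.
\end{equation}
\end{thm}

Let $L^2_d(M)$ be the closed span of the $L^2$ eigenfunctions. For the $j$-th cusp, let $\omega_j(\rho)$ be the Lebesgue measure of $\{x\in\R/\mathbb Z: x+ie^\rho\in\Omega\}$. We call $\Omega$ \emph{thick} if there are $R_0,c_0>0$ such that
\begin{equation}\label{e:thick}
\int_a^{a+R_0}\omega_j(\rho)\,d\rho\geq c_0\quad\text{for all $j$ and all }a\geq0 .
\end{equation}
The main result solves the observability problem for open subsets of $M$.

\begin{thm}\label{t:observe}
Let $\Omega\subset M$ be a nonempty open set and $T>0$. Consider the inequality
\begin{equation}\label{e:observe}
\|u_0\|_{L^2(M)}^2\leq K\int_0^T\|e^{it\Delta}u_0\|_{L^2(\Omega)}^2dt .
\end{equation}
\begin{enumerate}
\item[(a)] There exists $K$ such that \eqref{e:observe} holds for all $u_0\in L^2_d(M)$.
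\item[(b)] There exists $K$ such that \eqref{e:observe} holds for all $u_0\in L^2(M)$ if and only if $\Omega$ is thick.
\end{enumerate}
\end{thm}

By duality we obtain exact control.

\begin{thm}\label{t:control}
Assume one of the following:
\begin{enumerate}
\item[(a)] $Z$ is a hyperbolic polygon of finite area with at least one ideal vertex, its other angles are submultiples of $\pi$, $\Delta$ is the Dirichlet Laplacian, and $\Omega\subset Z$ is any nonempty open set;
\item[(b)] $Z=M$ and $\Omega$ is a thick open set.
\end{enumerate}
Then for all $T>0$ and $u_0,u_1\in L^2(Z)$ there exists $f\in L^2((0,T)\times\Omega)$ such that the solution of $(i\partial_t+\Delta)u=f1_\Omega$, $u(0)=u_0$, satisfies $u(T)=u_1$.
\end{thm}

\begin{rem}
For example, an ideal triangle is controlled from an arbitrarily small disk, although it is unbounded. The surface $M$ is controlled from one strip $\{0<x<\e,\ y>1/\e\}$ in each cusp, although infinitely many closed geodesics miss this set when $\e$ is small.
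\end{rem}

\subsection{Control for Schr\"odinger equations}
Lebeau \cite{lebeau} proved observability under the geometric control condition of \cite{blr}. The theorem of Jin \cite{jin}, which needs no condition on $\Omega$, was extended to compact Anosov surfaces by Dyatlov--Jin--Nonnenmacher \cite{djn}. Fu--Gong--Wang \cite{fgw} treated periodic sets on virtually abelian covers of compact hyperbolic surfaces. These works rely on the fractal uncertainty principle of Bourgain--Dyatlov \cite{bd}, applied to the porous set of geodesics which avoid $\Omega$. When there are cusps, that set need not be porous.

Thickness characterizes observability on the real line, by Huang--Wang--Wang \cite{hww}, Martin--Pravda-Starov \cite{mp} and Su--Sun--Yuan \cite{ssy}. On surfaces with cusps, Deleporte--Rouveyrol \cite{dr} showed that a thickness condition governs spectral inequalities and the heat equation. We know of no earlier version of Theorems \ref{t:observe} and \ref{t:control}.

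\subsection{Control for eigenfunctions}
The method applies to both parts of the spectrum. We normalize the Eisenstein series $E_j(z,s)$ as in \cite{iwaniec}.

\begin{thm}\label{t:eigen}
For every nonempty open set $\Omega\subset M$ there exists $c>0$ such that $\|u\|_{L^2(\Omega)}\geq c\|u\|_{L^2(M)}$ for all $L^2$ eigenfunctions $u$. Moreover, for $E=E_j(\cdot,\frac12+i\lambda)$ and all large $\lambda$,
\begin{equation}\label{e:eis}
\|E\|_{L^2(\Omega)}^2\geq c\big(\log\lambda+\|E\|^2_{L^2(H\leq\log\lambda)}\big).
\end{equation}
\end{thm}

On the modular surface, Hecke--Maass forms equidistribute by Lindenstrauss \cite{lin} and Soundararajan \cite{sound}. So do Eisenstein series, by Luo--Sarnak \cite{ls}, whose asymptotics show that $\log\lambda$ in \eqref{e:eis} is optimal.

For general $M$, Cohen--Li--Tao \cite{clt} recently showed that cusp forms cannot lose all their mass to the cusps; see also the nonlinear uncertainty principle of Cohen--Dyatlov \cite{cd}. Proposition \ref{p:escape} below is a statement of that type, and we do not claim the absence of total escape as new. We include a proof of the form we need. To our knowledge, the lower bounds on an \emph{arbitrary} open set in Theorems \ref{t:semi} and \ref{t:eigen} are new. They come from Proposition \ref{p:dich}, where Beurling's gap theorem takes the place of the fractal uncertainty principle, so that no porosity is needed.

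\subsection{Notations}
Unmarked norms are $L^2$ norms. We put
$$h=1/(2\lambda),\qquad L=\log(1/h).$$
Limits and $o(\cdot)$ refer to a sequence $\lambda\to\infty$. We omit its index and pass to subsequences freely. Let $G=\mathrm{PSL}_2(\R)$ and
$$n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\bn_y=\begin{pmatrix}1&0\\y&1\end{pmatrix},\quad
a_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\quad
\iota=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Thus $n_xa_t=a_tn_{e^tx}$, $\bn_ya_t=a_t\bn_{e^{-t}y}$, $\bn_y\iota=\iota n_{-y}$ and $\iota a_t=a_{-t}\iota$. The space $X=\Gamma\backslash G$ projects to $M$ by $g\mapsto g\cdot i$. We normalize the Haar measure $dg$ to project to the area, and regard functions on $M$ as functions on $X$. The geodesic flow is $g\mapsto ga_t$. We fix a left invariant metric on $G$ and write $\|b\|_{\rm Lip}$ for the sum of the supremum norm and the Lipschitz constant.

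For $\psi\in L^2(\R)$ we write $\psi_t(x)=e^{t/2}\psi(e^tx)$ and
$$\hat\psi(y)=(2\pi)^{-1/2}\!\int e^{-ixy}\psi(x)dx,\qquad
\mathcal F\psi(y)=(2\pi h)^{-1/2}\!\int e^{ixy/h}\psi(x)dx.$$
Finally, $\gamma(x)=\pi^{-1/4}e^{-x^2/2}$.

\section{Proof of the semiclassical estimate}

\subsection{Microlocal lifts}
We use a version of the lift of Zelditch \cite{zel} and Wolpert \cite{wol}, whose estimates are uniform in the cusps. The principal series representation $\pi_r$ acts on $L^2(\R)$ by
$$\pi_r(g)\psi(x)=|cx+d|^{-1-2ir}\psi\Big(\frac{ax+b}{cx+d}\Big),\qquad g^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
The Lie algebra acts by the operators $q\partial_x+(\frac12+ir)q'$, where $q$ is a polynomial of degree at most two. The functions
$$e_k^r(x)=\pi^{-1/2}\Big(\frac{x-i}{x+i}\Big)^k(1+x^2)^{-1/2-ir},\qquad k\in\mathbb Z,$$
form an orthonormal basis, on which the generator of rotations ($q=1+x^2$) acts by $2ik$. We have $\pi_r(n_y)\psi=\psi(\cdot-y)$ and $\pi_r(a_t)\psi=e^{irt}\psi_t$. Also
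\begin{equation}\label{e:nbar}
\|\pi_r(\bn_y)\gamma_t-e^{ixy/h}\gamma_t\|\to0\quad\text{if }|r-\lambda|\leq1,\ \ |y|e^{-t}=o(h^{1/2}).
\end{equation}
Indeed, by Taylor's formula the unit vector $(e^{-ixy/h}\pi_r(\bn_y)\gamma_t)_{-t}$ converges pointwise to $\gamma$.

Let $P=(-\Delta-\frac14)_+^{1/2}$ and let $\mathcal E_\lambda$ be the range of $1_{[\lambda-1,\lambda+1]}(P)$. Take a unit vector $u\in\mathcal E_\lambda$, and let $\sigma_u$ be its spectral measure for $P$. There is a unique isometry
$$J_u:L^2(\sigma_u;L^2(\R))\to L^2(X)$$
which intertwines $\int^\oplus\pi_r$ with right translations and sends $F(r)e_0^r$ to $F(P)u$. This is standard: the two families of vectors have the same matrix coefficients by the spherical mean value formula, and the first family generates the whole space.

Let $I_u:L^2(\R)\to L^2(X)$ be the restriction of $J_u$ to sections independent of $r$, and put
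$$u(t)=e^{it(P-\lambda)}u,\qquad m_t^u=|I_u\gamma_t|^2dg .$$
Then $m_t^u$ is a probability measure, and
\begin{equation}\label{e:flow}
(I_u\psi)(ga_s)=e^{i\lambda s}(I_{u(s)}\psi_s)(g),\qquad
\int b(ga_s)\,dm^u_t=m_{t-s}^{u(-s)}(b).
\end{equation}

\begin{lem}\label{l:lift}
Let $b:X\to\R$, $\|b\|_{\rm Lip}\leq1$, and $Q_b=I_u^*bI_u$. For Schwartz functions $\varphi,\psi$, with $N(\varphi)=\|\varphi\|+\|x\varphi\|+\|x^2\varphi'\|$, we have
\begin{equation}\label{e:comm}
\begin{split}
|\langle Q_b\varphi',\psi\rangle+\langle Q_b\varphi,\psi'\rangle|&\leq C\|\varphi\|\|\psi\|,\\
|\langle Q_bx\varphi,\psi\rangle-\langle Q_b\varphi,x\psi\rangle|&\leq ChN(\varphi)N(\psi).
\end{split}
\end{equation}
Moreover,
\begin{align}
|m^u_t(b)-m^u_{L/2}(b)|&\leq C(e^{-t}+e^{t-L})&&\text{for }0\leq t\leq L,\label{e:squeeze}\\
\Big|m^u_{L/2}(b)-\int_Mb|u|^2\Big|&\leq Ch^{1/2}&&\text{if $b$ is a function on $M$.}\label{e:base}
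\end{align}
\end{lem}
\begin{proof}
For \eqref{e:comm}, integrate by parts on $X$ along the generators of $n_y$ and $\bn_y$. They act as $-\partial_x$ and $ix/h+x^2\partial_x+(1+2i(r-\lambda))x$.

Define $Q^t$ by $\langle Q^t\varphi,\psi\rangle=\langle Q_b\varphi_t,\psi_t\rangle$. Since $\partial_t\gamma_t=-\frac12((x-\partial_x)x\gamma)_t$, \eqref{e:comm} gives, for $t\geq0$,
\begin{equation*}
\begin{split}
\partial_tm^u_t(b)&=-\operatorname{Re}\langle Q^t(x-\partial_x)x\gamma,\gamma\rangle\\
&=-\operatorname{Re}\langle Q^tx\gamma,(x+\partial_x)\gamma\rangle+O(e^{-t}+he^t).
\end{split}
\end{equation*}
As $(x+\partial_x)\gamma=0$, integration in $t$ yields \eqref{e:squeeze}.

Now let $b$ be a function on $M$, $\phi_k=J_ue_k^r$ and $b_k=\langle b\phi_k,\phi_k\rangle$. The conjugate vector fields $\mathcal X^\pm$ given by $q=\pm(x\mp i)^2/(2i)$ satisfy $\mathcal X^\pm e_k^r=(\frac12+ir\pm k)e_{k\pm1}^r$. Integrating by parts,
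$$O(1)=\langle b\mathcal X^+\phi_k,\phi_{k+1}\rangle+\langle b\phi_k,\mathcal X^-\phi_{k+1}\rangle=(i\lambda+k)(b_{k+1}-b_k)+O(1).$$
Hence $|b_k-b_0|\leq Ch|k|$. Write $\gamma_{L/2}=\sum c_ke_k^\lambda$. Applying the generator of rotations gives $\sum k^2|c_k|^2\leq C/h$. Since $e_k^r=(1+x^2)^{-i(r-\lambda)}e_k^\lambda$, we have $I_u\gamma_{L/2}=\sum c_k\phi_k+O(h)$. By rotation invariance $\langle b\phi_k,\phi_l\rangle=0$ for $k\neq l$. Therefore $m^u_{L/2}(b)=\sum|c_k|^2b_k+O(h)=b_0+O(h^{1/2})$, which is \eqref{e:base}.
\end{proof}

\subsection{Full support or total escape}
If $H(g)>0$, then $g\cdot i$ lies in a horoball covering a cusp neighborhood. Let $p(g)\in\R\cup\{\infty\}$ be the image of its base point under $g^{-1}$. As long as $g\cdot z$ is in this horoball,
\begin{equation}\label{e:height}
e^{H(g\cdot z)}=e^{H(g)}\frac{(1+p^2)\operatorname{Im}z}{|z-p|^2},\qquad p=p(g),
\end{equation}
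where the fraction means $\operatorname{Im}z$ if $p=\infty$.

We compactify $X$ to $\overline X=X\sqcup(\R\cup\{\infty\})$ by declaring that $g\to p$ when $H(g)\to\infty$ and $p(g)\to p$. The right action of $G$ extends continuously by $p\cdot g=g^{-1}(p)$. By convolution on $G$, Lipschitz functions are dense in $C(\overline X)$.

If $\|(P-\lambda)u\|\to0$, then by \eqref{e:flow} and \eqref{e:squeeze} every weak limit of $m^u_{L/2}$ on $\overline X$ is a flow invariant probability measure. Since $p\cdot a_t=e^tp$, it is carried by $X\cup\{0,\infty\}$. The point $0$ represents mass going up a cusp, and $\infty$ represents mass coming down.

The next proposition compares a state with its evolution over twice the Ehrenfest time. Such a comparison was used for quantum cat maps by Faure--Nonnenmacher \cite{fn}.

\begin{prop}\label{p:dich}
Let $u\in\mathcal E_\lambda$ be unit vectors with $\|(P-\lambda)u\|\to0$. Assume that $m^u_{L/2}\to\mu^+$ and $m^{u(L)}_{L/2}\to\mu^-$ on $\overline X$, and that each of $\mu^\pm$ vanishes on some nonempty open subset of $X$. Then
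$$\mu^+(\{\infty\})+\mu^-(\{0\})\geq1.$$
\end{prop}

We use two classical theorems. By Hedlund \cite{hedlund}, the orbit $\{gn_x\}_{x\in\R}$ is dense in $X$ unless $ga_{-t}$ diverges as $t\to+\infty$. Likewise $\{g\bn_y\}_{y\in\R}$ is dense unless $ga_t$ diverges.

Beurling's gap theorem \cite[VII.A]{koosis} concerns a finite complex measure which vanishes on intervals $(c_j,d_j)$, with $0<c_1<d_1<c_2<\cdots$ and $\sum(d_j-c_j)^2/c_j^2=\infty$. If its Fourier transform vanishes on an interval, the measure is zero. We need the following consequence.
\begin{itemize}
\item[(B)] Let $J\subset\R\setminus\{0\}$ be a compact interval of positive length and $R_j\to\infty$. If a tempered distribution $\mathcal T$ vanishes near every $R_jJ$ and $\hat{\mathcal T}$ vanishes on an open interval, then $\mathcal T=0$.
\end{itemize}
To deduce it, apply the theorem to $\chi\cdot(\mathcal T*\varphi)\in L^1$, where $\varphi,\hat\chi\in C_0^\infty$ are supported near $0$.

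\begin{proof}[Proof of Proposition \ref{p:dich}]
\emph{Step 1.} We claim that for $b\in C(\overline X)$ and Schwartz $\psi$,
\begin{align}
\int b(g)|I_u\psi|^2dg&\to\iint b(gn_{-x})|\psi(x)|^2d\mu^+(g)dx,\label{e:lim+}\\
\int b(ga_{-L})|I_u\psi|^2dg&\to\iint b(g\bn_{-y})|\hat\psi(y)|^2d\mu^-(g)dy.\label{e:lim-}
\end{align}
We may take $b$ real and Lipschitz. By \eqref{e:comm}, any weak operator limit of $Q_b$ commutes with $x$, so it is multiplication by some $q\in L^\infty$. Testing on $\pi_r(n_{x_0})\gamma_t$ with $t$ fixed and using \eqref{e:squeeze}, we get
$$\int q(x)\gamma_t(x-x_0)^2dx=\int b(gn_{-x_0})d\mu^++O_{b,x_0}(e^{-t}).$$
Letting $t\to\infty$ at the Lebesgue points of $q$ proves \eqref{e:lim+}.

By \eqref{e:flow}, the left side of \eqref{e:lim-} equals $\int b|I_{u(L)}\psi_L|^2dg$. By the first bound in \eqref{e:comm}, any limit of this quadratic form commutes with $\partial_x$, so it is a Fourier multiplier. We identify it in the same way, testing on $\psi=e^{ixy_0}\gamma_{-t}$. For this function $\psi_L=\pi_r(\bn_{y_0})\gamma_{L-t}+o(1)$ by \eqref{e:nbar}.

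\emph{Step 2.} We construct a random nonzero distribution. Let $\mathsf h_k$, $k\geq0$, be the Hermite functions and $\Sigma$ the unit sphere of $\ell^2$. Each $\zeta\in\Sigma$ defines a nonzero tempered distribution
$$\mathcal T_\zeta(\psi)=\sum_k(1+k)^2\zeta_k\langle\psi,\mathsf h_k\rangle.$$
For fixed $\psi$ this is a bounded continuous function of $\zeta$.

Put $z(g)=((1+k)^{-2}I_u\mathsf h_k(g))_k$. Let $\mathbb P_\lambda$ be the image of $\|z(g)\|^2dg$ under
$$g\mapsto(g_+,g_-,\zeta)=\big(g,\ ga_{-L},\ z(g)/\|z(g)\|\big)\in\overline X\times\overline X\times\Sigma .$$
Its mass is $\sum(1+k)^{-4}$, and $\int\sum(1+k)^2|\zeta_k|^2d\mathbb P_\lambda=\sum(1+k)^{-2}$. So the family is tight, and we may assume $\mathbb P_\lambda\to\mathbb P$ weakly.

We have $\|z(g)\|\mathcal T_\zeta(\psi)=I_u\psi(g)$ almost everywhere. Hence
\begin{equation}\label{e:law}
\int b(g_\pm)|\mathcal T_\zeta(\psi)|^2d\mathbb P=\text{the right side of \eqref{e:lim+}, respectively \eqref{e:lim-}}.
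\end{equation}
This holds for continuous $b$, hence for all bounded Borel $b$. Take $\psi=\mathsf h_k$ and sum with weights $(1+k)^{-4}$. We find that, once $\mathbb P$ is normalized, $g_+$ is distributed as $gn_{-x}$, where $g$ has law $\mu^+$ and $x$ is an independent real random variable. Similarly $g_-$ is distributed as $g\bn_{-y}$, with $g$ of law $\mu^-$.

In particular the events $g_+=\infty$ and $g_-=0$ have probabilities $\mu^+(\{\infty\})$ and $\mu^-(\{0\})$. It remains to show that almost surely one of them occurs.

\emph{Step 3.} Let $K^\pm\subsetneq X$ be the support of $\mu^\pm|_X$, and $F^\pm=K^\pm\cup\{0,\infty\}$. For an open interval $J$, apply \eqref{e:law} with $\psi\in C_0^\infty(J)$ and with $b$ the indicator of $\{g:gn_J\cap F^+=\emptyset\}$. The right side is zero. Using countably many $J$ and $\psi$, we see that almost surely $\mathcal T_\zeta$ vanishes on every open interval $J$ with $g_+n_J\cap F^+=\emptyset$. In the same way $\hat{\mathcal T}_\zeta$ vanishes on $-J$ whenever $g_-\bn_J\cap F^-=\emptyset$.

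Suppose that $g_+\neq\infty$ and $g_-\neq0$. If $g_-\notin X$, then $g_-\bn_y\in F^-$ for only one $y$. If $g_-\in X$, then its orbit under $\bn_y$ is almost surely dense, by Poincar\'e recurrence and Hedlund's theorem. In both cases $\hat{\mathcal T}_\zeta$ vanishes on an interval.

If $g_+\notin X$, then $\mathcal T_\zeta$ is supported at one point, and (B) gives $\mathcal T_\zeta=0$. If $g_+\in X$, then almost surely $g_+=gn_x$, where $ga_{-t_j}\to g$ for some $t_j\to\infty$. Thus $g_+a_{-t_j}\to g$. By Hedlund's theorem there is a compact interval $J\not\ni0$ of positive length with $gn_J\cap K^+=\emptyset$. Since $K^+$ is closed and flow invariant, the set
$$g_+n_{e^{t_j}J}=g_+a_{-t_j}n_Ja_{t_j}$$
misses $K^+$ for large $j$. Again (B) gives $\mathcal T_\zeta=0$, which is impossible.
\end{proof}

\subsection{Excursions into the cusps}
Geodesics which stay mostly in the cusps have half of the maximal entropy \cite{elmv,kklm}. This is exactly the borderline of the weighted entropic uncertainty principle of Anantharaman--Nonnenmacher \cite{an}. Following Dyatlov--Zahl \cite{dz}, we gain at the borderline by an $L^4$ estimate.

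Fix $\e\in(0,1/8)$. For $R=R(\e)\geq1$ to be chosen, let $\theta=\min(1,(2R+4-H)_+)$ and
$$S(g;s,t)=\frac{H(ga_t)-H(ga_s)}2+\int_s^t\Big(\frac12-\e-\theta(ga_\tau)\Big)d\tau,\qquad s\leq t.$$
This is additive in the time interval, and $-2(t-s)\leq S(g;s,t)\leq t-s$. Since $H$ and $\theta$ are $1$-Lipschitz on $M$,
\begin{equation}\label{e:dist}
|S(gn_x;s,t)-S(gn_{x'};s,t)|\leq2e^t|x-x'|.
\end{equation}

For $\varphi\geq0$ on $\R$, let $\mathcal M_s\varphi$ be the supremum of its averages over intervals of length $e^{-s}$. If $s_0\leq\dots\leq s_n$ and $\varphi_j^*(x)=\sup\{\varphi_j(x'):|x-x'|\leq e^{-s_j}\}$, then
\begin{equation}\label{e:product}
\mathcal M_{s_0}(\varphi_1\cdots\varphi_n)\leq\prod_{j=1}^n2\mathcal M_{s_{j-1}}\varphi_j^*.
\end{equation}
This follows by induction, cutting an interval of length $e^{-s_0}$ into pieces of length between $e^{-s_1}/2$ and $e^{-s_1}$. The next lemma is an integral inequality of the kind used in \cite{kklm}.

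\begin{lem}\label{l:volume}
If $R$ is large, then $\mathcal M_s\big(e^{S(gn_x;s,t)}\big)\leq C_\e$ for all $g$ and all $s\leq t$.
\end{lem}
\begin{proof}
Let $x\in[0,1]$. If $H(g)\leq R+2$, then $\theta(gn_xa_\tau)=1$ for $0\leq\tau\leq R$, so $S(gn_x;0,R)\leq-\e R$. Otherwise all these points lie over one horoball, and \eqref{e:height} gives
$$e^{S(gn_x;0,R)}\leq e^{-\e R}\Big(\frac{(x-p)^2+1}{(x-p)^2+e^{-2R}}\Big)^{1/2}.$$
In both cases $\int_0^1e^{S(gn_x;0,R)}dx\leq CRe^{-\e R}$. Choose $R$ with $2e^2CRe^{-\e R}\leq1$. Cut $[s,t]$ into steps of length $R$ and one shorter step, and apply \eqref{e:dist} and \eqref{e:product}.
\end{proof}

From now on
$$t_0=\tfrac3{10}L,\qquad t_1=\tfrac7{10}L,\qquad W=Le^{-t_0},\qquad S(g)=S(g;t_0,t_1).$$
For an integer $\ell\geq1$ put
$$\mathcal D_\ell^\pm=\{g:\ 16\ell\leq H(g)\leq16\ell+1,\ \ e^{8\ell-1}\leq\pm p(g)\leq e^{8\ell+25}\}.$$
Such a $g$ is on its way down from a depth of about $24\ell$. The sign is the direction in which it winds around the cusp.

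Let $\ell_0$ be a large integer. An \emph{itinerary} $\fw$ is a possibly empty family of disjoint intervals $[s_j,s_j+17\ell_j]\subset[t_0,t_1]$, with integers $s_j$ and $\ell_j\geq\ell_0$, together with signs $\pm_j$. We say that $g$ \emph{follows} $\fw$ if $ga_{s_j}\in\mathcal D_{\ell_j}^{\pm_j}$ for all $j$. Put
$$V_\fw(g)=\sum_jS(g;s_j+16\ell_j,s_j+17\ell_j),\qquad
w_\fw(g)=1_{\{g\text{ follows }\fw\}}\,e^{(S(g)+V_\fw(g))/2}.$$

\begin{lem}\label{l:pair}
Let $\ell_0=\ell_0(\e)\geq50$ be large enough, and let $L$ be large. Then there are at most $e^{\e L}$ itineraries, and for all $\fw$, $g\in X$ and $z\in\R$,
\begin{equation}\label{e:pair}
\mathcal M_{t_0}\big(w_\fw(gn_x)w_\fw(gn_{z-x})\big)\leq e^{\e L}.
\end{equation}
If $g$ follows $\fw$, then
\begin{equation}\label{e:gain}
V_\fw(g)\geq\frac14\sum_j\ell_j-\int_{t_0}^{t_1}\theta(ga_\tau)d\tau .
\end{equation}
\end{lem}
\begin{proof}
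A block of $\ell_0$ consecutive integers contains at most one left endpoint and one right endpoint. So there are at most $(2(\ell_0+1)^2)^{L/\ell_0+1}\leq e^{\e L}$ itineraries.

Let $g\in\mathcal D_\ell^\pm$, $p=p(g)$ and $|x|\leq2$. Choose $g_0\in G$ which maps $\{\operatorname{Im}z>1\}$ to the horoball containing $g\cdot i$, so that $g_0n_1g_0^{-1}\in\Gamma$. By \eqref{e:height}, the M\"obius map $\xi=g_0^{-1}g$ is $\xi(x)={\rm const}+e^{H(g)}(1+p^2)/(p-x)$. Hence
$$\xi'(x)\asymp e^{16\ell},\qquad\frac{\xi''(x)}{\xi'(x)}=\frac2{p-x},\qquad
gn_x=g_0\,n_{\xi(x)}\,a_{-\log\xi'(x)}\,\bn_{1/(x-p)}.$$
Thus for $\tau\geq0$ the point $gn_xa_{16\ell+\tau}$ is $O(e^{-\tau})$ close to $g_0n_{\xi(x)}a_{\tau+c}$, where $c=16\ell-\log\xi'(x)=O(1)$. It follows that
\begin{equation}\label{e:periodic}
H(gn_xa_{16\ell})\leq C,\qquad S(gn_x;0,16\ell)\leq C,\qquad e^{S(gn_x;16\ell,17\ell)}\leq Cq(\xi(x)),
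\end{equation}
where $q(v)=e^{S(g_0n_v;0,\ell)}$. The first bound gives \eqref{e:gain}.

The function $q$ has period $1$, and its mean is at most $C_\e$ by Lemma \ref{l:volume}. Also $q\leq e^\ell$, and $|q'|\leq2e^{2\ell}$ by \eqref{e:dist}. So its Fourier coefficients have $\ell^1$ norm $O(e^{2\ell})$.

Now take $g_1,g_2\in\mathcal D_\ell^\pm$ with the same sign, and let $p_k,\xi_k,q_k$ be associated with $g_k$. We claim that
\begin{equation}\label{e:indep}
\int_{-2}^2q_1(\xi_1(x))q_2(\xi_2(-x))dx\leq C_\e .
\end{equation}
Put $v=\xi_1(x)$ and $\Psi(v)=\xi_2(-x)$. The integral is at most $Ce^{-16\ell}\int_Jq_1(v)q_2(\Psi(v))dv$, where $|J|\asymp e^{16\ell}$. We have $|\Psi'|\asymp1$ and, because $p_1p_2>0$,
$$\Big|\frac{\Psi''}{\Psi'}\Big|=\frac1{\xi_1'(x)}\Big|\frac2{p_1-x}+\frac2{p_2+x}\Big|\asymp e^{-24\ell}.$$
Van der Corput's lemma gives $\int_Je^{2\pi i(jv+k\Psi(v))}dv=O(e^{12\ell})$ for all integers $j$ and $k\neq0$. So the nonconstant modes of $q_2$ contribute $O(e^{4\ell+12\ell})$ to the integral over $J$. The constant mode contributes at most $C_\e|J|$. This proves \eqref{e:indep}.

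Finally, apply \eqref{e:product} to the partition of $[t_0,t_1]$ into the intervals of $\fw$ and the gaps between them. For a gap, the factor $\mathcal M\varphi^*$ is at most $C_\e$ by \eqref{e:dist}, the Cauchy--Schwarz inequality and Lemma \ref{l:volume}.

For an interval $[s,s+17\ell]$ of $\fw$, consider an interval of length $e^{-s}$ on which $\varphi^*\not\equiv0$. It lies within $2e^{-s}$ of a point $x_0$ for which $g_1=gn_{x_0}a_s$ and $g_2=gn_{z-x_0}a_s$ belong to the same $\mathcal D_\ell^\pm$. After rescaling, \eqref{e:dist}, \eqref{e:periodic} and \eqref{e:indep} bound the average of $\varphi^*$ by $C_\e$. There are at most $2L/\ell_0+1$ factors and $C_\e$ does not depend on $\ell_0$, so \eqref{e:pair} follows.
\end{proof}

Let $V(g)\geq0$ be the maximum of $V_\fw(g)$ over the itineraries which $g$ follows. For $|x|,|y|\leq W$ define
$$\alpha_g^+(x)=S(gn_x),\qquad\alpha_g^-(y)=(S+V)(g\bn_y\iota),$$
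and put $\alpha_g^\pm=-4L$ outside $[-W,W]$.

\begin{lem}\label{l:up}
For large $L$, all $g\in X$ and all $f\in L^2(\R)$,
$$\int\alpha_g^+|f|^2dx+\int\alpha_g^-|\mathcal Ff|^2dy\leq(\tfrac25+7\e)L\|f\|^2 .$$
\end{lem}
\begin{proof}
For bounded compactly supported $v,w\geq0$, the Cauchy--Schwarz inequality gives $|(w^{1/2}\varphi)*(w^{1/2}\varphi)|^2\leq(w*w)\,(|\varphi|^2*|\varphi|^2)$. By H\"older's inequality and Plancherel's theorem,
$$\|v^{1/4}\mathcal F^{-1}w^{1/2}\varphi\|^4\leq\|v\|_{L^1}\|\mathcal F^{-1}w^{1/2}\varphi\|_{L^4}^4\leq h^{-1}\|v\|_{L^1}\|w*w\|_{L^\infty}\|\varphi\|^4 .$$
Take $v(x)=e^{S(gn_x)}$ and $w(y)=w_\fw(g\iota n_{-y})$, both restricted to $[-W,W]$. By Lemmas \ref{l:volume} and \ref{l:pair}, the constant is at most $C_\e h^{-1}W^2e^{\e L}\leq e^{(2/5+2\e)L}$.

Partition $[-W,W]$ according to the itinerary which realizes $V$, and sum. The parts with $|x|>W$ or $|y|>W$ have norm $O(1)$, since $\alpha_g^\pm\leq L$. So $B=\|e^{\alpha_g^+/4}\mathcal F^{-1}e^{\alpha_g^-/4}\|$ satisfies $B^4\leq e^{(2/5+7\e)L}$. We have the operator inequality $e^{\alpha_g^+/2}\leq B^2\mathcal F^{-1}e^{-\alpha_g^-/2}\mathcal F$, and the lemma follows because the logarithm is operator monotone.
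\end{proof}

\subsection{Excluding total escape}

\begin{prop}\label{p:escape}
Let $u\in\mathcal E_\lambda$ be unit vectors with $L\|(P-\lambda)u\|\to0$ and $\|u\|_{L^2(H>AL)}\to0$. Then $u$ does not converge to $0$ in $L^2_{\rm loc}(M)$.
\end{prop}
\begin{proof}
Assume that it does. We may assume that the law of $H/L$ under $|u|^2$ converges to a probability measure $\nu$ on $[0,A]$. Let $\kappa=\max\supp\nu$. Below, the constants $\eta,c>0$ depend only on $\nu$, and $\e$ is chosen after them.

\emph{Step 1: stationarity.} Let $m^+=m^u_{t_1}$, and let $m^-$ be the image of $m^u_{t_0}$ under $g\mapsto g\iota$. We have $u(s)=u+o(1)$ for $|s|\leq L$. So \eqref{e:flow} and Lemma \ref{l:lift} give, for functions $b$ on $M$,
$$\int b(ga_s)dm^\pm=\int_Mb|u|^2+o(\|b\|_{\rm Lip})$$
uniformly for $-t_0+\sqrt L\leq s\leq t_1-\sqrt L$. Since $H(ga_s)$ is $1$-Lipschitz in $s$, the following hold under $m^\pm$.
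\begin{enumerate}
\item[(i)] The law of $H(ga_s)/L$ tends to $\nu$, uniformly for $s\in[-t_0,t_1]$. With probability $1-o(1)$, $H(ga_s)\leq(\kappa+o(1))L$ for all such $s$.
\item[(ii)] For fixed $Y$, the expected measure of $\{s\in[t_0,t_1]:H(ga_s)\leq Y\}$ is $o(L)$.
\end{enumerate}
By (i), the bounded variable $(H(ga_{t_1})-H(ga_{t_0}))/L$ has mean $o(1)$. With (ii), this gives
\begin{equation}\label{e:meanS}
\int S\,dm^\pm=(\tfrac12-\e)\tfrac25L+o(L).
\end{equation}

\emph{Step 2: uncertainty.} Define a unit vector in $L^2(X\times\R)$ by
$$f(g,x)=\gamma_{t_0}(x)\,(I_u\gamma_{t_1})(gn_x).$$
Thus $f(\cdot,x)$ is $I_u$ applied to the function $x'\mapsto\gamma_{t_0}(x)\gamma_{t_1}(x'-x)$. Replacing $\gamma_{t_0}(x)$ by $\gamma_{t_0}(x')$ changes $f$ by $O(e^{t_0-t_1})$. Since $t_0+t_1=L$, the transform $\mathcal F$ in $x$ sends $\gamma_{t_1}(x'-x)$ to $e^{ix'y/h}\gamma_{t_0}(y)$. The mass of $\gamma_{t_0}$ outside $[-W,W]$ is $o(1)$, and $We^{-t_0}=o(h^{1/2})$. So \eqref{e:nbar} gives
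$$\mathcal Ff(g,y)=\gamma_{t_0}(y)\,(I_u\gamma_{t_0})(g\bn_y)+o_{L^2}(1).$$

Hence $gn_x$ has law $m^+$ under $|f|^2$. Up to $o(1)$ in total variation, $g\bn_y\iota$ has law $m^-$ under $|\mathcal Ff|^2$. Apply Lemma \ref{l:up} to $f(g,\cdot)$, integrate in $g$, and use \eqref{e:meanS}. This gives
\begin{equation}\label{e:meanV}
\int V\,dm^-\leq8\e L+o(L).
\end{equation}

\emph{Step 3: excursions.} An excursion is a maximal time interval spent in one horoball. By \eqref{e:height}, along a finite excursion
$$H(ga_t)=d-\log\cosh(t-t_*),\qquad|p(ga_t)|=e^{t-t_*},$$
where $d$ is the top depth and $t_*$ is the time of the top. Suppose $\ell=\lfloor d/24\rfloor\geq\ell_0$, and let $s$ be the first integer after $t_*$ with $H(ga_s)\leq16\ell+1$. Then $s=t_*+8\ell+O(1)$ and $ga_s\in\mathcal D_\ell^+\cup\mathcal D_\ell^-$. We call $[s,s+17\ell]$ the window of the excursion. The union of the excursion and its window is an interval of length at most $50\ell$.

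If $\kappa>0$, then for small $\eta$ and $s_*\in[0,L/2]$ consider the event
$$\mathcal B(s_*)=\{g:H(ga_{s_*})\geq(\kappa-\eta)L,\ \ H(ga_{s_*\pm3\eta L})\leq(\kappa+\eta)L\}.$$
By (i), its probability is at least $\nu((\kappa-\eta,\infty))-o(1)$, which is bounded below. On this event there is an excursion with
\begin{equation}\label{e:top}
t_*=s_*+O(\eta L),\qquad d=\kappa L+O(\eta L).
\end{equation}
We now reach a contradiction in each of three cases.

\emph{Case $\kappa=0$.} By (i), with probability $1-o(1)$ every excursion meets $[t_0,t_1]$ in a set of length $o(L)$. Consider the excursions with $\ell\geq\ell_0$ which lie in $[t_0,t_1]$ together with their windows. By (ii), with probability $1-o(1)$ they cover a length of at least $L/5$.

A finite family of intervals has a disjoint subfamily covering half of its union. So $g$ follows an itinerary with $\sum\ell_j\geq L/500$. By \eqref{e:gain} and (ii), $\int Vdm^-\geq L/2000-o(L)$. This contradicts \eqref{e:meanV} for small $\e$.

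\emph{Case $0<\kappa\leq1/2$.} Take $s_*=t_0+L/100-\kappa L/3$. On $\mathcal B(s_*)$ the window of the excursion \eqref{e:top} starts at $t_0+L/100+O(\eta L)$ and has length $17\kappa L/24+O(\eta L)$. Since $\frac1{100}+\frac{17}{48}<\frac25$, it lies in $[t_0,t_1]$ for small $\eta$. By \eqref{e:gain} and (ii), $\int Vdm^-\geq cL-o(L)$. This again contradicts \eqref{e:meanV}.

\emph{Case $\kappa>1/2$.} For $|x|,|y|\leq W$ and $|s|\leq3\eta L$ we have
$$H(gn_xa_s)=H(ga_s)+o(1),\qquad H(g\bn_y\iota a_s)=H(ga_{-s})+o(1).$$
So $\mathcal B(0)$ also has probability bounded below under the $g$-marginal of $|f|^2$. Moreover, for $g\in\mathcal B(0)$ both $g'=gn_x$ and $g'=g\bn_y\iota$ satisfy \eqref{e:top} with $s_*=0$. Therefore
$$H(g'a_{t_0})=(\kappa-\tfrac3{10})L+O(\eta L),\qquad H(g'a_{t_1})\leq|\kappa-\tfrac7{10}|L+O(\eta L),$$
and $S(g')\leq\big(\frac15-\min(\kappa-\frac12,\frac15)+O(\eta)\big)L$.

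Use this bound for $g\in\mathcal B(0)$, and use Lemma \ref{l:up} with $V\geq0$ for the other $g$. We get
$$\int Sdm^++\int Sdm^-\leq(\tfrac25+7\e-c)L+o(L),$$
which contradicts \eqref{e:meanS} for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:semi}]
Suppose \eqref{e:semi} fails. By the spectral theorem, $\lambda\|(P-\lambda)u\|\leq\|(\Delta+\frac14+\lambda^2)u\|$. After projecting to $\mathcal E_\lambda$ and normalizing, we get unit vectors $u\in\mathcal E_\lambda$ with
$$\|u\|_{L^2(\Omega)}+\|u\|_{L^2(H>AL)}+L\|(P-\lambda)u\|\to0.$$
Let $\mu$ be a limit of $m^u_{L/2}$ on $\overline X$. It vanishes over $\Omega$ by \eqref{e:base}. Since $u(L)-u\to0$, Proposition \ref{p:dich} applies with $\mu^+=\mu^-=\mu$ and gives $\mu(X)=0$. By \eqref{e:base}, $u\to0$ in $L^2_{\rm loc}$. This contradicts Proposition \ref{p:escape}.
\end{proof}

\section{Proof of the remaining theorems}

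In the $j$-th cusp we write $\rho=\log y$ and $u=e^{\rho/2}v_j(\rho)+u^\perp$, where $u^\perp$ has mean zero in $x$. The first term has norm $\|v_j\|_{L^2(d\rho)}$, and $\Delta+\frac14$ acts on $v_j$ as $\partial_\rho^2$. The Poincar\'e inequality on $\R/\mathbb Z$ gives
\begin{equation}\label{e:poincare}
\|u^\perp\|_{L^2(H>Y)}\leq e^{-Y}\|\nabla u\|,\qquad Y\geq0 .
\end{equation}
In the next three subsections, $\mathcal H$ denotes either $L^2_d(M)$, with $\Omega$ any nonempty open set, or $L^2(M)$, with $\Omega$ a thick open set.

\subsection{Stationary observability}

\begin{prop}\label{p:stat}
For all $u\in\mathcal H$ in the domain of $\Delta$,
\begin{align}
\|u\|&\leq C\|u\|_{L^2(\Omega)}+C\tau^{-1/2}\log\tau\,\|(\Delta+\tau)u\|&&\text{for large }\tau,\label{e:high}\\
\|u\|&\leq C_\tau\|u\|_{L^2(\Omega)}+C_\tau\|(\Delta+\tau)u\|&&\text{for every }\tau\geq0.\label{e:low}
\end{align}
\end{prop}
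\begin{proof}
We first show that, uniformly in $\tau\geq0$,
\begin{equation}\label{e:tail}
\begin{split}
\|u\|_{L^2(H>Y)}\leq{}& C\|u\|_{L^2(\Omega)}+C(1+\tau)^{-1/2}\|(\Delta+\tau)u\|\\
&+Ce^{-Y}\|\nabla u\|+\eta(Y)\|u\|,
\end{split}
\end{equation}
where $\eta(Y)\to0$ as $Y\to\infty$. For $\mathcal H=L^2_d(M)$ this follows from \eqref{e:poincare}, because only the finitely many eigenfunctions with eigenvalue below $\frac14$ contribute to $v_j$.

Now let $\Omega$ be thick. On every interval $I\subset[0,\infty)$ of length $R_0$ we claim that
$$\|v\|_{L^2(I)}\leq C\|\omega_j^{1/2}v\|_{L^2(I)}+C(1+\tau)^{-1/2}\|v''+(\tau-\tfrac14)v\|_{L^2(I)}.$$
By variation of constants it suffices to treat homogeneous solutions of norm one. For these, the measure of $\{|v|<\delta\}\cap I$ tends to $0$ with $\delta$, uniformly in $\tau$. For bounded $\tau$ this is compactness. For large $\tau$, one of $\operatorname{Re}v$ and $\operatorname{Im}v$ is a sinusoid with amplitude bounded below. Choose $\delta$ so that this measure is at most $c_0/2$. Then \eqref{e:thick} gives $\int_I\omega_j|v|^2\geq c_0\delta^2/2$, which proves the claim. Summing over intervals which tile $[Y,\infty)$ and using \eqref{e:poincare}, we get \eqref{e:tail}.

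Note that $\|\nabla u\|^2\leq\tau\|u\|^2+\|u\|\|(\Delta+\tau)u\|$. For \eqref{e:high}, write $\tau=\frac14+\lambda^2$, insert \eqref{e:tail} with $Y=2\log\lambda$ into \eqref{e:semi}, and absorb the small terms.

If \eqref{e:low} fails, there are unit vectors $u_n\in\mathcal H$ with $\|u_n\|_{L^2(\Omega)}+\|(\Delta+\tau)u_n\|\to0$. By \eqref{e:tail} and Rellich's theorem, a subsequence converges in $L^2(M)$. The limit is a nonzero eigenfunction vanishing on $\Omega$, which contradicts analyticity.
\end{proof}

\subsection{Observability with error}
We now take the Fourier transform in time, as in Burq--Zworski \cite{bz} and Jin \cite{jin}.

\begin{prop}\label{p:error}
For every $T>0$ there exist $C,\Lambda>0$ such that for all $u_0\in\mathcal H$,
$$\|u_0\|^2\leq C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\Omega)}dt+C\|1_{[0,\Lambda]}(-\Delta)u_0\|^2 .$$
\end{prop}
\begin{proof}
Fix $\chi\in C_0^\infty((0,T))$ with $\|\chi\|=1$, and put
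$$U(\tau)=(2\pi)^{-1/2}\int e^{it\tau}\chi(t)e^{it\Delta}u_0\,dt=\hat\chi(-\Delta-\tau)u_0\in\mathcal H .$$
Then $\int\|U\|^2d\tau=\|u_0\|^2$ and $\int\|(\Delta+\tau)U\|^2d\tau=\|\chi'\|^2\|u_0\|^2$. By \eqref{e:high} and Plancherel's theorem,
$$\int_{\Lambda/2}^\infty\|U\|^2d\tau\leq C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\Omega)}dt+C\frac{\log^2\Lambda}{\Lambda}\|u_0\|^2 .$$
By the spectral theorem,
$$\int_{-\infty}^{\Lambda/2}\|U\|^2d\tau\leq\|1_{[0,\Lambda]}(-\Delta)u_0\|^2+\|u_0\|^2\int_{\Lambda/2}^\infty|\hat\chi|^2 .$$
Add these bounds and take $\Lambda$ large.
\end{proof}

\subsection{Removing the error}
The error term is not compact when there is continuous spectrum. We therefore run the uniqueness-compactness argument of \cite{blr} on spectral measures.

\begin{proof}[Proof of Theorem \ref{t:observe}]
Suppose that $u_n\in\mathcal H$ are unit vectors with
$$\int_0^T\|e^{it\Delta}u_n\|_{L^2(\Omega)}^2dt\to0.$$
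We may assume that their spectral measures for $-\Delta$ converge vaguely to a measure $\sigma$ on $[0,\infty)$. Take $\Lambda$ from Proposition \ref{p:error} for the time $T/2$. That proposition gives $\sigma([0,\Lambda])>0$.

Let $F=\hat\varphi$ with $\varphi\in C_0^\infty((0,T/2))$. Since $F(-\Delta)=(2\pi)^{-1/2}\int\varphi(s)e^{is\Delta}ds$, we have $\|e^{it\Delta}F(-\Delta)u_n\|_{L^2(\Omega)}\to0$ uniformly for $0\leq t\leq T/2$. Apply Proposition \ref{p:error} and \eqref{e:low} to $F(-\Delta)u_n$, and let $n\to\infty$:
$$\int|F|^2d\sigma\leq C\int_{[0,\Lambda]}|F|^2d\sigma,\qquad
\int|F|^2d\sigma\leq C_\tau^2\int|s-\tau|^2|F(s)|^2d\sigma(s).$$

The class of such $F$ is stable under multiplication by polynomials. It also contains functions without zeros on any given compact set. Replacing $F$ by $s^kF$ in the first inequality and letting $k\to\infty$, we find $\supp\sigma\subset[0,\Lambda]$. By the Weierstrass theorem, the second inequality then holds for every continuous $F$. But it is false when $\tau\in\supp\sigma$ and $F$ is a narrow bump at $\tau$. This proves (a) and the sufficiency in (b).

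If $\Omega$ is not thick, then in some cusp there are intervals $I_n\subset[0,\infty)$ of length $2n$ with $\int_{I_n}\omega_j\to0$. Evolve a normalized Gaussian centered in $I_n$ by $e^{it(\partial_\rho^2-1/4)}$, cut it off smoothly to $I_n$, and multiply by $e^{\rho/2}$. The resulting function has norm $1-o(1)$ and solves the Schr\"odinger equation on $[0,T]\times M$ up to $o(1)$ in $L^2$. Its squared norm on $\Omega$ is $O(\int_{I_n}\omega_j)$. By Duhamel's formula, \eqref{e:observe} fails.
\end{proof}

\subsection{From observability to control}
\begin{proof}[Proof of Theorem \ref{t:control}]
In case (a), let $\Gamma$ be the orientation preserving subgroup of the reflection group of $Z$. Then $M$ is the double of $Z$, and the Dirichlet Laplacian is the restriction of $\Delta$ to odd functions. For odd functions every $v_j$ vanishes, so this restriction has compact resolvent by \eqref{e:poincare}. Hence odd functions lie in $L^2_d(M)$.

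Thus \eqref{e:observe} holds on $L^2(Z)$ in both cases. Following Lions \cite{lions}, consider the map
$$f\mapsto-i\int_0^Te^{i(T-t)\Delta}1_\Omega f(t)dt.$$
Its adjoint is bounded below by \eqref{e:observe}, so it maps $L^2((0,T)\times\Omega)$ onto $L^2(Z)$. Take for $f$ a preimage of $u_1-e^{iT\Delta}u_0$.
\end{proof}

\subsection{Eisenstein series}
\begin{proof}[Proof of Theorem \ref{t:eigen}]
The first assertion is a special case of Theorem \ref{t:observe}(a). For the second we may take $\Omega$ bounded. The zero modes of $E$ are $v_k=\alpha_ke^{i\lambda\rho}+\beta_ke^{-i\lambda\rho}$ with $\sum|\alpha_k|^2=\sum|\beta_k|^2=1$, and $E^\perp$ decays exponentially \cite{iwaniec}.

Fix a smooth real function $\chi$ equal to $1$ on $(-\infty,3]$ and to $0$ on $[4,\infty)$. For $|t|\leq2L$, let $E^t\in L^2(M)$ be obtained from $E$ by replacing each $v_k$ with
$$\alpha_ke^{i\lambda\rho}\chi\Big(\frac{\rho+t}L\Big)+\beta_ke^{-i\lambda\rho}\chi\Big(\frac{\rho-t}L\Big).$$
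Put $\mathcal A=-h(\Delta+\frac14+\lambda^2)$ and $N=\|E^0\|$. A direct computation gives
\begin{equation}\label{e:Et}
\partial_tE^t=i\mathcal AE^t+O_{L^2}(h),\qquad\|\mathcal AE^t\|=O(L^{-1/2}),\qquad N^2\geq cL .
\end{equation}
Theorem \ref{t:semi} with $A=5$ and \eqref{e:poincare} yield $N\leq C\|E\|_{L^2(\Omega)}+CL^{1/2}$. So it suffices to exclude a sequence with $\|E\|^2_{L^2(\Omega)}=o(L)$. Along such a sequence $N^2\asymp L$.

Let $u$ be the normalized projection of $E^0$ to $\mathcal E_\lambda$. On $\mathcal E_\lambda$ we have $\mathcal A=P-\lambda+O(h)$, and on its complement $|\mathcal A|\geq\frac12$. By \eqref{e:Et},
$$\|(P-\lambda)u\|=O(1/L),\qquad u(t)=E^t/N+O_{L^2}(1/L).$$
The function $\Phi(t)=\int_M\min(H,7L)|u(t)|^2$ therefore has bounded derivative. We also have
$$\partial_t^2\int_0^\infty\rho\,\chi\Big(\frac{\rho\pm t}L\Big)^2d\rho=1,$$
and the oscillating cross terms are $O(hL)$. Hence
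$$\Phi(L)-2\Phi(0)+\Phi(-L)=2L^2/N^2+O(1)\geq cL .$$

Let $\delta(g)=H(ga_1)-H(g)$ and $D(t)=m^{u(t)}_{L/2}(\delta)$. The mass of $u(t)$ at depth greater than $6L$ is $o(1)$ by \eqref{e:poincare}. So \eqref{e:flow} and Lemma \ref{l:lift} give $D(t)=\Phi(t-1)-\Phi(t)+o(1)$ uniformly for $|t|\leq L$. It follows that
$$\int_{-L}^0\big(D(t+L)-D(t)\big)dt\leq-cL+o(L).$$
Choose $\tau\in[-L,0]$ with $D(\tau+L)-D(\tau)\leq-c/2$. Proposition \ref{p:dich} applies to the sequence $u(\tau)$, since both limits $\mu^\pm$ vanish over $\Omega$.

By \eqref{e:height}, $\delta$ extends continuously to $\overline X$ with $\delta(0)=1$ and $\delta(\infty)=-1$. Also $\int_X\delta\,d\mu^\pm=0$: apply flow invariance to $\min(H,Y)$ and let $Y\to\infty$. Therefore
$$-c/2\geq\mu^-(\delta)-\mu^+(\delta)\geq2\big(\mu^-(\{0\})+\mu^+(\{\infty\})\big)-2\geq0 .$$
This contradiction proves \eqref{e:eis}.
\end{proof}

\end{document}
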